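# POPPED CYCLES AND THE ZERO–ONE LAW FOR EXCITED RANDOM WALKS IN ALL DIMENSIONS

Claude

*Autonomous unpublished manuscript*

We consider nearest-neighbor walks on $\mathbb Z^d$ that leave each site according to a random stack of arrows. The stacks at different sites are i.i.d., but the arrows within a stack may depend on one another in any way. If every finite word has positive probability, we prove that transience in a given direction has probability zero or one, and that the walk has a deterministic limiting velocity. This settles both questions for excited random walks in i.i.d. elliptic cookie environments, in every dimension. Kalikow's zero–one conjecture for random walks in random environments is a special case.

**1. Introduction.** Let $d\ge1$ and $\mathcal E=\{\pm e_1,\dots,\pm e_d\}$. To each $x\in\mathbb Z^d$ attach a *stack* $\xi_x=(\xi_x(1),\xi_x(2),\dots)\in\mathcal E^{\mathbb N}$ of *arrows*. The walk $X^y$ starts at $y$ and, on its $k$th visit to a site $x$, moves to $x+\xi_x(k)$. We write $X=X^0$. We assume throughout that the stacks are i.i.d. under $\mathbb P$ and that

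$$\mathbb P[\xi_0\text{ begins with }w]>0\qquad\text{for every finite word }w\text{ over }\mathcal E.\tag{1}$$

EXAMPLE 1. Let $\omega(x,\cdot)$, $x\in\mathbb Z^d$, be i.i.d. strictly positive probability vectors on $\mathcal E$. Given $\omega$, draw all arrows independently, those at $x$ from $\omega(x,\cdot)$. Then $X$ has the averaged law of a random walk in an i.i.d. elliptic random environment (RWRE).

EXAMPLE 2. Instead, draw $\xi_x(k)$ from a strictly positive vector $\omega(x,k,\cdot)$, where the sequences $(\omega(x,k,\cdot))_{k\ge1}$ are i.i.d. in $x$. Then $X$ is the excited random walk in an i.i.d. elliptic cookie environment [2, 8]. There may be infinitely many cookies per site, with drifts in arbitrary directions.

EXAMPLE 3. Let the walk leave $x$ in direction $e$ with probability proportional to $f_e(k)$, where $k$ counts its earlier steps from $x$ to $x+e$, and the $f_e$ are arbitrary positive functions. The stacks of this reinforced walk are generated by independent urns.

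For $\ell\in\mathbb R^d\setminus\{0\}$, set $A_\ell=\{\lim_{t\to\infty}X_t\cdot\ell=\infty\}$. Our main results are the following.

THEOREM 1. *For all $d\ge1$ and $\ell\ne0$, $\mathbb P[A_\ell]\in\{0,1\}$.*

THEOREM 2. *For all $d\ge1$, there is a deterministic $v\in\mathbb R^d$ such that $X_t/t\to v$, $\mathbb P$-a.s.*

For RWRE, the question goes back to Kalikow [7], and Zerner and Merkl [16] answered it in $d=2$. Bramson, Zeitouni and Zerner [4] showed that, in $d\ge3$, independence cannot be weakened to polynomial mixing, and listed the i.i.d. case as their Open Problem 3. (See [6] for a mixing counterexample in the plane.) Berger [3] excluded two nonzero velocities in $d\ge5$. The conjecture was recently proved in the preprints [10], for i.i.d. elliptic environments, and [11], for uniformly elliptic environments with finite range of dependence. So Theorem 1 is not new for Example 1. We do not use these results.

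For excited random walks, Kosygina and Zerner [8] proved the zero–one law for $A_\ell\cup A_{-\ell}$ and asked when it holds for $A_\ell$. Amir, Berger and Orenshtein [1] answered this in $d=1$. The published laws of large numbers that we know of in $d\ge2$ need further hypotheses, such as conditions on the drifts [9].

One difficulty is that an excited walk is not a Markov chain, even in a fixed environment. Two RWRE paths that meet have the same conditional future, and this is the starting point of [16]. Two excited paths that meet need not. We use instead the cycle-popping property of stacks [5, 14]. Most of our work goes into the next statement.

THEOREM 3. *For all $d\ge1$ and $\ell\neq0$, $\mathbb P[A_\ell]\,\mathbb P[A_{-\ell}]=0$.*

We sketch the proof, calling $\ell$ "up." In the example of [4], ascending paths are insulated from descending ones. We show that i.i.d. stacks cannot supply such insulation.

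Suppose both directions are possible, and start a second walk high on an ascending path. Whenever it fails to keep descending, restart it one step below its lowest point. There are only polynomially many places to begin, so a union bound shows that few of the restarts follow a long run. Restarts far from the ascending path are then few as well, and we can remove them at bounded cost each. A restart close to the ascending path lets us divert that path downward. The resulting U-turns have too much total probability.

The regeneration structure is that of Sznitman and Zerner [13], and the deduction of Theorem 2 follows the plan of [15]. Attaching a backward path to a forward one is an idea from [3]. We also claim no novelty for the general plan of bounding regeneration radii and then weighing polynomially many endpoints against logarithmically many scales, which we believe is followed in [10] too. The estimates that replace the Markov property are Propositions 7 and 8.

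Section 2 collects facts about stacks and regeneration. Section 3 bounds the sideways motion of the walk. Sections 4 and 5 contain the two main estimates, and Section 6 combines them to prove Theorem 3. Theorems 1 and 2 are deduced in Section 7, and Section 8 lists open problems.

We use the following conventions. After relabeling the axes and rescaling $\ell$, we may assume $\ell_1=1=|\ell|_\infty$. The *height* of $x$ is $h(x)=x\cdot\ell$, so one step changes the height by at most 1. The 1-norm is $|\cdot|$. Set $\kappa=\min_e\mathbb P[\xi_0(1)=e]>0$, $\mathcal F_t=\sigma(X_0,\dots,X_t)$, and

$$T_k=\inf\{t:h(X_t)\ge k\},\qquad \sigma=\inf\{t:h(X_t)<0\},\qquad M=\sup_{t<\sigma}h(X_t).$$

Since $M$ is finite when $\sigma$ is,

$$\theta(r):=\mathbb P[\sigma<\infty,\ M\ge r]\to0\qquad\text{as }r\to\infty.\tag{2}$$

Constants $C$ may change from line to line.

**2. Stacks and regeneration.** The event that a walk begins with a given finite path prescribes an initial word in each stack, and nothing else. This has two consequences.

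First, at a finite stopping time $T$, the stacks outside $\{X_t:t<T\}$ are i.i.d. with their original law, given $\mathcal F_T$. We call them *fresh*.

Second, let $\gamma$ be an infinite path from 0 that visits each site finitely often. Let $\mathbb P_\gamma$ be the product measure under which each stack is conditioned to begin with the word that $\gamma$ reads from it. On $A_\ell$, the conditional law of $\xi$ given $X$ is $\mathbb P_X$. Indeed, for a cylinder event $B$, one has $\mathbb P[B\mid\mathcal F_t]=\mathbb P_X[B]$ for all large $t$.

We need the following form of cycle popping.

LEMMA 4. *Let $S\subset\mathbb Z^d$. Suppose that $X^x$ first hits $S$ at the site $a$ and at time $s$, and that $X^y$ first hits $S$ at $b\ne a$. Remove the arrows used in the first $s$ steps of $X^x$. In the remaining stacks, the walk from $y$ still first hits $S$ at $b$.*

PROOF. We use induction on $s$. Suppose first that $X_0^x,\dots,X_s^x$ are distinct. If $X^y$ met this path before hitting $S$, it would follow the top arrows along the path to $a$. So it does not, and the removal does not affect it.

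Otherwise, the first loop closed by $X^x$ is a cycle of top arrows outside $S$. Any walk, on first meeting this cycle, goes around it once. Removing the arrows of the cycle therefore deletes at most this one loop from each walk, and does not change where the walk first hits $S$. It shortens $X^x$ and leaves the same stacks after $X^x$ hits $S$. The induction hypothesis applies. □

Set $D=A_\ell\cap\{\sigma=\infty\}$, which depends only on the stacks in $\{h\ge0\}$. Write $\beta=\mathbb P[D]$ and, if $\beta>0$, $\hat{\mathbb P}=\mathbb P[\,\cdot\mid D]$. Call $t\ge1$ a *regeneration time* if $X_t=X_{t-1}+e_1$ and

$$h(X_s)\le h(X_t)-1\ \text{ for }s<t,\qquad h(X_s)\ge h(X_t)\ \text{ for }s\ge t.$$

Denote these times by $\tau_1<\tau_2<\cdots$, and set $\tau_0=0$.

LEMMA 5. *Assume $\mathbb P[A_\ell]>0$.*

(a) *One has $\beta>0$.*

(b) *Almost surely on $\{\sup_th(X_t)=\infty\}$, $A_\ell$ occurs and all $\tau_i$ are finite.*

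(c) *Under either $\hat{\mathbb P}$ or $\mathbb P[\,\cdot\mid A_\ell]$, for $i\ge1$, the family $(\xi_{X_{\tau_i}+x})_{h(x)\ge0}$ is independent of $(X_t)_{t\le\tau_i}$ and has the law of $(\xi_x)_{h(x)\ge0}$ under $\hat{\mathbb P}$.*

(d) *One has $\mu:=\hat{\mathbb E}[h(X_{\tau_1})]<\infty$.*

PROOF. (a) There are $K\in\mathbb N$ and finite words $w_x$, for $x\in\Gamma=\{-e_1,\dots,-Ke_1\}$, such that the following event has positive probability: $A_\ell$ occurs, $\inf_th(X_t)\ge-K$, and $X$ reads exactly $w_x$ at each $x\in\Gamma$. This event has the form

$$E\cap\{\xi_x\text{ begins with }w_x\text{ for all }x\in\Gamma\},$$

where $E$ depends on the stacks off $\Gamma$. Replace each $w_x$ by $e_1w_x$. By (1), the new event has positive probability. On it, $X^{-Ke_1}$ goes straight to 0 and then escapes upward without going below height $-K$.

(b) Given $\mathcal F_{T_k}$, with $T_k<\infty$, the probability that $A_\ell$ occurs and $T_k+1$ is a regeneration time is at least $\kappa\beta$. Apply Lévy's zero–one law.

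(c) Let $\pi$ be a possible value of $(X_t)_{t\le\tau_i}$, ending at $z$. The event that $A_\ell$ occurs and this value is taken is the intersection of two events: $X$ begins with $\pi$, and $D$ occurs for the stacks seen from $z$. They depend on the stacks in $\{h<h(z)\}$ and in $\{h\ge h(z)\}$, respectively.

(d) By the bound in (b), the $\hat{\mathbb P}$-expected number of regenerations below height $n+2$ is at least $\kappa\beta n$. This number never exceeds $n+2$. If $\mu=\infty$, it would be $o(n)$ a.s. by (c), and hence $o(n)$ in mean. □

Under $\hat{\mathbb P}$, the *pieces* $(X_t-X_{\tau_{i-1}})_{\tau_{i-1}\le t\le\tau_i}$ are thus i.i.d., and each gains height at least 1.

In Sections 3–6 we assume, for a contradiction, that

$$\mathbb P[A_\ell]>0\quad\text{and}\quad\mathbb P[A_{-\ell}]>0.\tag{3}$$

A prime denotes the same object with $\ell$ and $e_1$ replaced by $-\ell$ and $-e_1$.

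**3. Sideways motion.** Let $\rho=\max_{t\le\tau_1}|X_t|_\infty$ be the radius of a piece. Very wide pieces would give the walk room to turn around in fresh territory.

LEMMA 6. *Under (3), $\hat{\mathbb P}[\rho>r]\le Cr^{-1/2}$. Consequently,*

$$\hat{\mathbb P}[\,|X_{\tau_n}|_\infty\le n^4\,]\to1.\tag{4}$$

PROOF. Set

$$q(r)=\hat{\mathbb P}[\rho>r]+\hat{\mathbb P}'[\rho'>r],\qquad \psi(r)=\frac1r\int_0^rq(s)\,ds.$$

Then $q\le\psi$ and $\psi(r)\to0$. Also, $r\psi(r)$ is the sum of the means of $\rho\wedge r$ and $\rho'\wedge r$, so it is at least 2 for $r\ge1$. If $q\le\psi/2$ eventually, integration gives $r\psi(r)\le Cr^{1/2}$, and we are done.

Otherwise, after possibly exchanging the two directions, $\hat{\mathbb P}[\rho>r]\ge\psi(r)/4$ along a sequence $r\to\infty$. Fix an integer $K>2\mu$. For such $r$, set

$$n=\Big\lfloor\frac1{100K\psi(r)}\Big\rfloor,\qquad \lambda=\frac r{4Kn}\ge25\,r\psi(r).$$

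Under $\hat{\mathbb P}$, the radii of the first $n$ pieces sum to less than $r/4$ with probability at least $1-4n\psi(r)\ge1/2$. Independently, one of the next $n$ pieces has radius exceeding $r$ with probability bounded away from 0. Also, $h(X_{\tau_{2n}})\le Kn$ with probability tending to 1.

When all three events occur, $X_t\cdot e>r/2$ for some $t\le\tau_{2n}$ and $e\in\mathcal E$. The function $f(x)=x\cdot e-\lambda h(x)$ then first reaches $[r/4,\infty)$ along $X$ at a time $T\in(\tau_n,\tau_{2n}]$. So, for a deterministic $e=e(r)$ and some $c>0$ independent of $r$,

$$\mathbb P[T<\sigma,\ n\le h(X_T)\le Kn]\ge c.\tag{5}$$

At time $T$, the stacks in $\{f\ge f(X_T)\}$ are fresh.

With probability at least $\kappa\beta'$, a walk in fresh stacks takes the step $-e_1$ and then realizes $D'$. Condition on this, and let $\rho_i'$ be the radii of its pieces. Truncate them at $r$ and apply the maximal ergodic inequality. With probability at least $1-Kn\psi(r)-2r\psi(r)/\lambda\ge1/2$,

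$$\rho_1'+\dots+\rho_k'\le\lambda k/2\qquad\text{for all }k\le Kn.$$

During the $k$th piece, the displacement $x$ then satisfies $h(x)\le-k$ and $|x|_\infty\le\lambda k$, so $f(x)\ge0$. This walk descends by more than $Kn$ while staying in $\{f\ge0\}$. Together with (5), this gives $\theta(n)\ge c\kappa\beta'/2$, contrary to (2). □

**4. Funnels.** We next show that an ascending walk rarely passes close to a likely route down. For $s\le h(u)$, set

$$G(u,s)=\{X^u\text{ enters }\{h<s\}\text{ before it enters }\{h>h(u)\}\}.$$

This event depends only on the stacks in $\{s\le h\le h(u)\}$.

Fix $R\in\mathbb N$ and let

$$F(u)=\{x:|x-u|_\infty\le R,\ h(x)>h(u)\}.$$

Every $x\in F(0)$ is joined to $e_1$ within $F(0)$. To see this, raise $x_1$ to $R$, bring the other coordinates to 0, beginning with those for which $x_i\ell_i\le0$, and lower $x_1$ to 1. The height first increases and then decreases to 1.

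Fix a spanning tree of $F(0)$ oriented toward $e_1$, and give $e_1$ the arrow $-e_1$. Let $\Phi_u$ be the event that the top arrows in $F(u)$ form the translate of this *funnel*. Its probability $\phi$ is positive and does not depend on $u$.

Suppose that $h(u)\ge0$, that $\Phi_u\cap G(u,0)$ occurs, and that $X$ enters $F(u)$ before time $\sigma$. Then $X$ follows the funnel to its first visit to $u+e_1$, and steps to $u$. Apply Lemma 4 with $x=0$ and $y=u$, taking for $S$ the half-space $\{h<0\}$ together with all sites of $\{h>h(u)\}$ that $X$ has not visited before $u+e_1$. We obtain

$$\sigma<\infty,\text{ and between that visit and }\sigma\text{ no new site of }\{h>h(u)\}\text{ is visited.}\tag{6}$$

Inserting a funnel therefore produces a U-turn. However, one U-turn might arise from insertions at many different places. The next proof controls this by a second moment.

PROPOSITION 7. *Let $0\le b_1\le b_2$ and $w>0$. Let $V_u$, for $b_1\le h(u)\le b_2$, be disjoint events with union $V$, such that:*

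(i) *$V_u$ is determined by the path $X$ and the stacks in $\{h>h(u)\}$;*

(ii) *on $V_u$, $D$ occurs and $X$ enters $F(u)$ before it enters $\{h>b_2\}$;*

(iii) *on $V_u$, $\mathbb P_X[G(u,0)]\ge w$.*

*Then*

$$\mathbb P[V]\le\frac{3+2dR}{\phi^2w^2}\,\mathbb P[\sigma<\infty,\ b_1\le M\le b_2+dR].$$

PROOF. Let $\tilde\xi$ be an independent copy of $\xi$. Let $\xi^u$ be $\xi$ with the stacks in $F(u)$ taken from $\tilde\xi$, and define $\xi^{u,z}$ in the same way for $F(u)\cup F(z)$. Call $u$ *active* if

$$\xi\in\Phi_u\cap G(u,0)\quad\text{and}\quad\xi^u\in V_u,$$

and let $Z$ be the number of active sites.

If $u$ is active, the walks in $\xi$ and $\xi^u$ agree until they enter $F(u)$. So (6) applies to $\xi$. In particular, $Z>0$ implies that $\sigma<\infty$ and $b_1\le M\le b_2+dR$ for $\xi$.

The configuration $\xi^u$ has law $\mathbb P$ and is independent of the stacks of $\xi$ in $F(u)$. It lies in $G(u,0)$ exactly when $\xi$ does. Hence

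$$\mathbb E[Z]=\phi\sum_u\mathbb P[V_u\cap G(u,0)].$$

By (i), $V_u$ and $G(u,0)$ are independent under $\mathbb P_X$. With (iii), this gives

$$\phi w\,\mathbb P[V]\le\mathbb E[Z]\le\mathbb P[V].\tag{7}$$

Let $u\ne z$ be active. The walk in $\xi$ visits both $u+e_1$ and $z+e_1$ before $\sigma$. If it visits $u+e_1$ first, then $h(z)+1\le h(u)$ by (6). Thus the heights of active sites differ by at least 1. For each active $u$, at most $dR$ active sites $z$ satisfy $h(u)-dR\le h(z)<h(u)$.

Now let $u$ and $z$ be active with $h(z)<h(u)-dR$, so that $F(z)\subset\{h<h(u)\}$. Then $\xi^u\in\Phi_z\cap G(z,0)\cap D$. By (6), the walk in $\xi^u$ never enters $F(z)$. Changing the stacks in $F(z)$ therefore changes neither this walk nor the stacks above $u$, and (i) gives $\xi^{u,z}\in V_u$. The pair $(\xi^z,\xi^{u,z})$ has the same law as $(\xi,\xi^u)$. So, for any $u$ and $z$ with $h(z)<h(u)-dR$,

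$$\mathbb P[u,z\text{ active}]\le\mathbb P[\xi^z\in V_z,\ \xi^{u,z}\in V_u]=\mathbb P[\xi\in V_z,\ \xi^u\in V_u].$$

The events $V_z$ are disjoint, so the sum over these $z$ is at most $\mathbb P[V_u]$. Consequently,

$$\mathbb E[Z^2]\le(1+2dR)\mathbb E[Z]+2\mathbb P[V]\le(3+2dR)\mathbb P[V].$$

The claim follows from (7) and $\mathbb E[Z]^2\le\mathbb E[Z^2]\,\mathbb P[Z>0]$. □

**5. Repairing failed descents.** Set $\beta_0=\beta'/4$ and fix $\varepsilon\in(0,\beta_0)$, to be specified in Section 6. Call $t$ a *cut time* of a path if the path is strictly above its time-$t$ height before $t$, and never above that height afterward.

By inner regularity, there is a compact set $\mathcal K_0$ of paths realizing $D'$ with $\mathbb P[X\in\mathcal K_0]\ge2\beta_0$. Since $\mathcal K_0$ is closed, we can choose $L\ge1$ so that

$$\mathbb P[X\notin\mathcal K_0,\ X\text{ agrees with a path of }\mathcal K_0\text{ up to time }L]\le\varepsilon/2.$$

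Let $\mathcal K$ be the closed set of paths in $\mathcal K_0$ that have a cut time $t\le L_1$ at height less than $-L$. By Lemma 5(b), we can choose $L_1$ so that $\mathbb P[X\in\mathcal K_0\setminus\mathcal K]\le\varepsilon/2$.

The *attempt* from $y$ is the walk $X^y$, stopped at the first time $\zeta$ at which it is no longer an initial segment of a path in $y+\mathcal K$. It *fails* if $\zeta<\infty$, and it is *long* if $\zeta>L$. By construction,

$$\mathbb P[\zeta=\infty]\ge\beta_0,\qquad\mathbb P[L<\zeta<\infty]\le\varepsilon.\tag{8}$$

The *turning point* of a failed attempt is the first of the lowest sites that it visits before time $\zeta$.

The *descent* from $y$ is a sequence of attempts with *starts* $y_1=y,y_2,\dots$. If the attempt from $y_i$ fails with turning point $z$, then $y_{i+1}=z-e_1$. The sequence ends with the first attempt that does not fail.

The *repaired path* follows each failed attempt until it first reaches its turning point. There it takes the step $-e_1$, which we call a *repair*, and continues with the next attempt. Its height tends to $-\infty$.

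We record two properties. First, the $i$th attempt reads only stacks in $\{h\le h(y_i)\}$, whereas

$$\text{the attempts before the }i\text{th read only stacks in }\{h>h(y_i)\}.\tag{9}$$

Second, set $R_0=(L+1)L_1$ and

$$\mathcal N(y)=\{u:|u-y|\le R_0,\ h(u)<h(y)-L\}.$$

Then

$$\text{the repaired path has a cut time }t\le R_0\text{ at a site of }\mathcal N(y).\tag{10}$$

Indeed, if each of the first $L+1$ attempts contributes fewer than $L_1$ steps before its repair, use $y_{L+2}$. Otherwise, use the first attempt that contributes at least $L_1$ steps, and the cut time from the definition of $\mathcal K$.

The next estimate bounds the cost of doing without the repairs.

PROPOSITION 8. *Let $\gamma$ be a path from 0 that visits each site finitely often. Let $y\in\mathbb Z^d$, $s<h(y)-R_0$ and $j\ge0$. Let $E$ be the event that the repaired path from $y$, up to its first entrance into $\{h<s\}$, makes at most $j$ repairs, none of them from a site of $\gamma$. Then*

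$$\mathbb P_\gamma[E]\le2\,(8/\kappa)^{j/2}\Big(\sum_{u\in\mathcal N(y)}\mathbb P_\gamma[G(u,s)]\Big)^{1/2}.$$

PROOF. All probabilities in this proof refer to $\mathbb P_\gamma$. For a finite path $\pi$, let $Q(\pi)$ be the probability that the walk from its initial site begins with $\pi$. Let $\Pi$ be the set of possible repaired paths from $y$, stopped on entering $\{h<s\}$.

If $X^y$ begins with $\pi\in\Pi$, then the walk from the site $u$ given by (10) follows the rest of $\pi$. So $G(u,s)$ occurs. Hence

$$W:=\sum_{\pi\in\Pi}Q(\pi)\le\sum_{u\in\mathcal N(y)}\mathbb P_\gamma[G(u,s)].\tag{11}$$

Consider one attempt. Let $0=r_1<r_2<\cdots$ be the times before $\zeta$ at which its height reaches a strict new minimum. Let $p_l$ be the conditional probability, given the attempt up to $r_l$, that $r_{l+1}$ does not exist. For a failed attempt, let $\Lambda$ be the sum of all its $p_l$.

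Since $e^p(1-p)\le1$, the process $e^{p_1+\dots+p_l}\mathbf 1\{r_{l+1}\text{ exists}\}$, $l\ge0$, is a supermartingale starting from 1. By the maximal inequality, the probability of failing with $\Lambda\ge t+1$ is at most $e^{-t}$. Thus $\mathbb E_\gamma[e^{\Lambda/2};\text{ failure}]\le2e^{1/2}<4$.

Let $E_i$ be the part of $E$ with exactly $i$ repairs, and let $\Lambda_k$ refer to the $k$th attempt. By (9),

$$\mathbb E_\gamma[e^{(\Lambda_1+\dots+\Lambda_i)/2};E_i]\le4^i.\tag{12}$$

On $E_i$, the stopped repaired path $\pi$ splits into segments $\pi^1,\dots,\pi^{i+1}$, separated by repairs. These segments lie in disjoint ranges of height. For $k\le i$, the segment $\pi^k$ determines $\Lambda_k$ and its last summand, which we denote by $p(\pi^k)$. The probability of a given path with a given splitting is

$$Q(\pi^{i+1})\prod_{k\le i}Q(\pi^k)\,p(\pi^k)\le\kappa^{-i}Q(\pi)\prod_{k\le i}p(\pi^k).$$

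The inequality holds because each repair is made from a site that $\pi$ visits only once and $\gamma$ does not visit. The top arrow there equals $-e_1$ with probability at least $\kappa$.

Fix $\pi$, multiply by $e^{-(\Lambda_1+\dots+\Lambda_i)/2}$, and sum over the splittings. Sum first over the end of $\pi^i$, then over the end of $\pi^{i-1}$, and so on. Each sum contributes at most

$$\sum_lp_le^{-(p_1+\dots+p_l)/2}\le\int_0^\infty e^{-t/2}\,dt=2.$$

Summing also over $\pi$ gives

$$\mathbb E_\gamma[e^{-(\Lambda_1+\dots+\Lambda_i)/2};E_i]\le(2/\kappa)^iW.\tag{13}$$

By (12), (13) and Cauchy–Schwarz, $\mathbb P_\gamma[E_i]\le(8/\kappa)^{i/2}W^{1/2}$. Sum over $i\le j$ and use (11). □

**6. Opposite directions cannot coexist.** We now run a descent from a high point of an ascending walk.

PROOF OF THEOREM 3. Assume (3). Define $c_0\in(0,1)$ by $(8/\kappa)^{c_0/2}=2^{1/16}$, and set $\delta=c_0\beta_0/20$. Choose $\varepsilon\in(0,\beta_0)$ with

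$$(\varepsilon/\beta_0)^\delta<2^{-12d}.\tag{14}$$

This fixes $L$ and $R_0$. In Section 4, take $R=R_0+L$. The constants below may depend on all these choices, but not on $m$, $a$, $g$ or $\eta$.

Let $m$ be large and $n=2^{3m}$. We work under $\hat{\mathbb P}$ and consider the descent from $X_{\tau_n}-e_1$. The *depth* of a site $x$ is $h(X_{\tau_n})-h(x)$. Call a start *near* if it is within distance $L$ of $\{X_t:t<\tau_n\}$, and *far* otherwise. The first start is near and has depth 1. Note that $X$ visits sites of positive depth only before $\tau_n$.

*Step 1: Typical descents.* For suitable constants $c_1,c_2>0$, let $\Omega_m$ be the event that:

(a) there are at most $c_1m$ attempts, and at most $\delta m$ of them are long;

(b) there are at most $c_0m/10$ far starts;

(c) for each integer $b\in[m,2m]$, at least $c_22^b$ of the sites $X_{\tau_i}$, $1\le i\le n$, have depth in $[\frac34 2^b,\,2^b-1]$.

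We claim that $\hat{\mathbb P}[\Omega_m]\to1$.

Under $\mathbb P$, the attempts in a descent from a deterministic site are i.i.d. up to translation, by (9). By (8), there are more than $k$ attempts with probability at most $(1-\beta_0)^k$, and more than $k$ long attempts with probability at most $(\varepsilon/\beta_0)^k$. By (4), it suffices to consider $C2^{12dm}$ initial sites. A union bound and (14) give (a).

For (b), condition on $X$. Whether an attempt from a far start is long depends only on stacks that neither $X$ nor any earlier attempt reads. So it is long with conditional probability at least $\beta_0$. The probability that there are at least $\lceil2\delta m/\beta_0\rceil$ far starts, but at most $\delta m$ long attempts, therefore tends to 0. Since $2\delta/\beta_0=c_0/10$, this gives (b).

Finally, the depths of $X_{\tau_{n-1}},X_{\tau_{n-2}},\dots$ are partial sums of i.i.d. variables that are at least 1 and have mean $\mu$. Since $n>2^{2m}$, the strong law gives (c) with $c_2=1/(5\mu)$.

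*Step 2: Many scales are crossed cheaply.* Set $I_m=(0,2^m]$, and $I_a=(2^{a-1},2^a]$ for integers $a>m$. Put $s_b=h(X_{\tau_n})-2^b+1$.

Let $y$ be a start with depth in $I_a$, and let $g\ge1$ be an integer. Call $y$ *$g$-cheap* if the event $E$ of Proposition 8 occurs with $\gamma=X$, $s=s_{a+g}$ and $j=c_0g$. The requirement $s<h(y)-R_0$ holds for large $m$.

Suppose that $\Omega_m$ occurs. Let $m=a_0<\dots<a_r$ be the indices $a<2m$ for which $I_a$ contains the depth of a near start. Set $a_{r+1}=2m$ and $g_i=a_{i+1}-a_i-1$.

Together, the attempts that are not long increase the depth by at most $Lc_1m<2^m$. So a long attempt occurs between any start in $I_{a_i}$ and any start in $I_{a_{i+2}}$. Hence $r\le2\delta m+1$, and

$$\sum_{i=0}^rg_i=m-r-1\ge\tfrac9{10}m-2.$$

For each $i$ with $g_i\ge1$, follow the repaired path from the last near start in $I_{a_i}$ until it enters $\{h<s_{a_i+g_i}\}$. All later starts on this stretch have depth at most $2^{a_{i+1}-1}$, so they are far. The repairs leading to them are therefore not made from sites of $X$.

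These stretches are disjoint. By (b), those with more than $c_0g_i$ repairs contribute at most $m/10$ to $\sum g_i$. Thus, on $\Omega_m$,

$$\sum_{a,g}g\,\mathbf 1\{\text{some near start in }I_a\text{ is }g\text{-cheap}\}\ge m/2.\tag{15}$$

Here and below, $a\ge m$, $g\ge1$ and $a+g\le2m$.

Fix $\eta\in(0,1)$ and set $w_g=\eta2^{-g/4}$. Call a near start $y$ in $I_a$ *$g$-exposed* if

$$\mathbb P_X[G(u,s_{a+g})]\ge w_g\qquad\text{for some }u\in\mathcal N(y).$$

Let $B_{a,g}$ be the event that there is such a start. Define

$$Y_1=\sum_{i\le c_1m}\sum_{g\ge1}g\,\mathbf 1\{y_i\text{ exists, is near and }g\text{-cheap, but is not }g\text{-exposed}\},$$

$$Y_2=\sum_{a,g}g\,\mathbf 1_{B_{a,g}}.$$

By (15), $Y_1+Y_2\ge m/2$ on $\Omega_m$.

*Step 3: Starts that are not exposed.* Condition on $X$ and on the attempts before the $i$th. This determines $y_i$, and whether it is near or $g$-exposed. By (9), the stacks in $\{h\le h(y_i)\}$ still have their law under $\mathbb P_X$. Proposition 8 bounds the conditional probability of the event in $Y_1$ by

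$$C2^{g/16}w_g^{1/2}=C\eta^{1/2}2^{-g/16}.$$

Therefore

$$\hat{\mathbb E}[Y_1]\le C\eta^{1/2}m.\tag{16}$$

*Step 4: Exposed starts.* Fix $a$ and $g$. For each integer $k\ge\frac342^{a+g}-1$, let $V(k)$ be the event that $D$ occurs and:

- some regeneration time $\tau$, necessarily unique, has $h(X_\tau)\in[k,k+1)$;
- the descent from $X_\tau-e_1$ has a start $y$ within distance $L$ of $\{X_t:t<\tau\}$, such that $h(y)\ge h(X_\tau)-2^a$ and $\mathbb P_X[G(u,0)]\ge w_g$ for some $u\in\mathcal N(y)$.

Choose the first such $y$, and then the lexicographically first such $u$. This partitions $V(k)$ into events $V_u$. We apply Proposition 7 with

$$b_1=k-2^a-R_0\ge2^{m-2},\qquad b_2=k.$$

Condition (i) follows from (9), and (iii) holds by definition. For (ii), let $z$ be a site within distance $L$ of $y$ that is visited before $\tau$. Then $h(z)\ge h(y)-L>h(u)$ and $|z-u|\le R$, so $z\in F(u)$. Moreover, $X$ stays below height $k$ before $\tau$.

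For large $m$, each value of $M$ lies in $[b_1,b_2+dR]$ for at most $2^{a+1}$ values of $k$. Hence

$$\sum_k\hat{\mathbb P}[V(k)]\le Cw_g^{-2}\,2^a\,\theta(2^{m-2}).\tag{17}$$

Let $V^j$ be the event that some $V(k)$ occurs with $\tau=\tau_j$. It depends only on the stacks in $\{h\ge0\}$, and $\sum_j\hat{\mathbb P}[V^j]$ equals the left-hand side of (17).

On $\Omega_m\cap B_{a,g}$, take any index $i$ provided by (c) for $b=a+g$. We check that the stacks seen from $X_{\tau_i}$ lie in $V^{n-i}$. The exposed start lies more than $R$ above $X_{\tau_i}$, so it is within distance $L$ of the path between $\tau_i$ and $\tau_n$. Since $h(X_{\tau_i})\ge s_{a+g}$, its site $u$ satisfies

$$\mathbb P_X[G(u,h(X_{\tau_i}))]\ge w_g.$$

This probability depends only on the path from time $\tau_i$ on, as required.

There are at least $c_22^{a+g}$ such indices. By Lemma 5(c),

$$c_22^{a+g}\,\hat{\mathbb P}[\Omega_m\cap B_{a,g}]\le\sum_j\hat{\mathbb P}[V^j].$$

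With (17), this gives $\hat{\mathbb P}[\Omega_m\cap B_{a,g}]\le C\eta^{-2}2^{-g/2}\theta(2^{m-2})$. Thus

$$\hat{\mathbb E}[Y_2;\Omega_m]\le C\eta^{-2}\theta(2^{m-2})\,m.\tag{18}$$

Combining (15), (16) and (18), we obtain

$$\tfrac12\hat{\mathbb P}[\Omega_m]\le C\eta^{1/2}+C\eta^{-2}\theta(2^{m-2}).$$

Let $m\to\infty$, using (2), and then let $\eta\to0$. This is a contradiction, so (3) is false. □

**7. The zero–one law and the velocity.** It remains to deal with walks that are transient in neither direction.

PROOF OF THEOREM 1. Assume $\mathbb P[A_\ell]>0$. Then $\mathbb P[A_{-\ell}]=0$ by Theorem 3. By Lemma 5(b), it suffices to show that

$$U=\{\sup_th(X_t)<\infty\}\setminus A_{-\ell}$$

is a null event. Suppose it is not.

Almost surely on $U$, for every $K\in\mathbb N$, the walk visits only finitely many sites of $\{h\ge-K\}$. Otherwise, it meets infinitely many of the half-lines $\{x+je_1:j\in\mathbb Z\}\cap\{h\ge-K\}$. Each time it meets a new one, it goes straight up to height at least $K'\in\mathbb N$ with conditional probability at least $\kappa^{K+K'}$. By Lévy's zero–one law, its height is then unbounded.

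So, a.s. on $U$, the set $S$ of sites visited infinitely often is nonempty and has a finite, nonempty set of highest points. We show that $S$ is finite.

Draw an edge from $x$ to $x+e$ if $e$ occurs infinitely often in $\xi_x$. Let $\mathcal C(z)$ consist of $z$ and the sites reachable from it along these edges. Whenever $\mathcal C(z)$ has a finite, nonempty set of highest points, let $z$ divide a unit mass equally among them. By translation invariance, each site receives expected mass at most 1, and so receives finite mass a.s.

Let $x$ be a highest point of $S$. For $z\in S$, one has $\mathcal C(z)\subset S$. So every site of $B=\{z\in S:x\in\mathcal C(z)\}$ sends $x$ a mass bounded away from 0, and $B$ is finite. An edge that ends in $B$ and is crossed infinitely often also starts in $B$. The walk therefore enters $B$ only finitely often. Since it visits $x\in B$ infinitely often, it eventually stays in $B$. Thus $S$ is finite.

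Consequently, there are a deterministic finite set $S_0\neq\varnothing$ and $K\in\mathbb N$ such that, with positive probability, the stacks in $S_0$ contain a total of at most $K$ arrows pointing out of $S_0$. Require also that the stack at each outside neighbor of $S_0$ begins with $K+1$ arrows into $S_0$. By (1), the combined event has positive probability. A walk that enters this trap never leaves it.

At each finite $T_k$, the walk has a fixed positive conditional probability of going straight up into a translate of the trap. Lévy's zero–one law now gives $\mathbb P[\sup_th(X_t)=\infty]=0$, which contradicts $\mathbb P[A_\ell]>0$. □

LEMMA 9. *If $\mathbb P[A_\ell]=0$, then $\limsup_th(X_t)/t\le0$ a.s.*

PROOF. For integers $n\ge K\ge1$, set

$$E_k(K,n)=\{T_k<\infty,\ h(X_{T_k+t}-X_{T_k})\ge t/K\text{ for }K\le t\le n\}.$$

Fix a path $\pi$ of length $K$ from 0. The probability that $X$ begins with $\pi$ and satisfies $h(X_t)\ge t/K$ for $K\le t\le n$ factors as $c(\pi)u_n(\pi)$. Here $c(\pi)$ is the probability that the stacks in $\{h<0\}$ begin with the words read by $\pi$, and $u_n(\pi)$ concerns the stacks in $\{h\ge0\}$.

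By (1), $c(\pi)>0$. Since $\mathbb P[A_\ell]=0$, it follows that $u_n(\pi)\to0$. At time $T_k$, the stacks in $\{h\ge h(X_{T_k})\}$ are fresh. Hence

$$\mathbb P[E_k(K,n)\mid\mathcal F_{T_k}]\le\chi(K,n):=\sum_\pi u_n(\pi),$$

and $\chi(K,n)\to0$ as $n\to\infty$. Also, $E_k(K,n)\in\mathcal F_{T_{k+n}}$. The strong law for bounded martingale differences, applied to each residue class modulo $n$, shows that a.s., for all $K$ and $n$,

$$\limsup_{N\to\infty}\frac1N\sum_{k\le N}\mathbf 1_{E_k(K,n)}\le\chi(K,n).\tag{19}$$

Now take any path with $\limsup_th(X_t)/t>0$, and mark the times $T_k$. Along some sequence $N\to\infty$, the marks have density bounded away from 0 in $[0,N]$. Along a subsequence, the empirical distributions of the first $N$ shifts of the sequence of steps and marks converge to a stationary law. Under this law, time 0 is marked with positive probability, and the height rises by at least $i-1$ from any mark to the $i$th mark after it.

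By the ergodic theorem, a.s. on the event that 0 is marked, the marks have positive frequency and the height has a positive limiting speed. So there are $K$ and $c>0$ such that, with probability $c$, time 0 is marked and the height at time $t$ is at least $t/K$ for all $t\ge K$.

Since $T_k\ge k$, the left-hand side of (19) is then at least $c$ for every $n$, for our original path. Such paths form a null set. □

PROOF OF THEOREM 2. Fix a coordinate $i$. If $\mathbb P[A_{e_i}]=\mathbb P[A_{-e_i}]=0$, then $X_t\cdot e_i/t\to0$ a.s. by Lemma 9.

Otherwise, Theorem 1 gives $\mathbb P[A_\ell]=1$ for $\ell=e_i$ or $\ell=-e_i$. For $j\ge1$ and $\tau_j\le t\le\tau_{j+1}$, one has $h(X_{\tau_j})\le h(X_t)\le h(X_{\tau_{j+1}})$. Lemma 5 and the strong law then give $h(X_t)/t\to\mu/\hat{\mathbb E}[\tau_1]$ a.s., where the limit is 0 if the denominator is infinite. □

**8. Open problems.** For i.i.d. uniformly elliptic RWRE in $d\ge2$, directional transience implies positive speed [12]. Our argument cannot by itself extend this, since it works equally in $d=1$, where the implication fails.

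OPEN PROBLEM 1. In Example 2, with $d\ge2$ and uniformly elliptic cookies, does $\mathbb P[A_\ell]=1$ imply $v\cdot\ell>0$?

Lemma 4 uses the fact that each step depends only on the stack at the current site.

OPEN PROBLEM 2. For $d\ge2$, does Theorem 1 hold for translation-invariant, uniformly elliptic walks whose steps may also depend on the history at neighboring sites?
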